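\documentclass[12pt, draftclsnofoot, onecolumn]{IEEEtran}

\usepackage{cite}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rk}{rank}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Explicit Binary Codes whose Codeword Polytopes Have Extension Complexity $2^{\Omega(n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An explicit family of $0/1$-polytopes in $\R^n$ with extension complexity $2^{\Omega(n)}$ is constructed. This is the largest possible order of growth, up to the constant in the exponent. Such polytopes were known to exist by a counting argument, while explicit constructions had reached $2^{\Omega(n/\log n)}$. The polytopes are convex hulls of binary linear codes, which are given by a closed formula involving the Fourier transform over the field with four elements. Consequently, every linear program that performs exact Maximum-Likelihood (ML) decoding of these codes has a number of inequalities that is exponential in the block length.

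An exponential bound is further obtained for explicit asymptotically good codes and, for any fixed $\varepsilon>0$, for explicit codes defined by parity checks of weight $O(n^{\varepsilon})$.
\end{abstract}

\section{Introduction}

\IEEEPARstart{L}{inear} programming is among the most widely used tools for discrete optimization. To minimize a linear cost over a set of binary vectors, one minimizes it over their convex hull, a \emph{$0/1$-polytope}. In communications, this idea underlies linear programming decoding \cite{feldman}: over a memoryless channel, Maximum-Likelihood (ML) decoding of a binary code is the minimization of a linear function over the convex hull of the codewords.

These polytopes typically have exponentially many facets. However, a polytope with many facets can be the projection of one with few, so that auxiliary variables may shrink a linear program dramatically. The least number of inequalities attainable in this way is the \emph{extension complexity} of the polytope. Lower bounds on this quantity are unconditional, in contrast to those derived from the NP-hardness of decoding \cite{berlekamp}.

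Every $0/1$-polytope in $\R^n$ is a projection of a simplex with at most $2^n$ facets. Rothvoss \cite{rothvoss_counting} showed by counting that some of them have extension complexity at least $2^{(1/2-o(1))n}$. His argument does not exhibit such a polytope. Nor does it apply to linear codes, of which there are only $2^{O(n^2)}$. This raises the problem of finding an \emph{explicit} family of $0/1$-polytopes in $\R^n$ with extension complexity $2^{\Omega(n)}$.

\subsection{Related Work and Contributions}

Yannakakis \cite{yannakakis} characterized extension complexity as the nonnegative rank of a slack matrix. Building on Razborov's analysis of set disjointness \cite{razborov}, Fiorini \emph{et al.} \cite{fiorini} proved superpolynomial lower bounds for the cut, stable set and traveling salesman polytopes, and Rothvoss \cite{rothvoss_matching} did so for the matching polytope. In terms of the dimension $n$, the strongest of these bounds have the form $2^{\Omega(\sqrt n)}$. Information-theoretic methods, originating in \cite{baryossef}, were brought to the subject in \cite{braverman,braun}.

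The closest earlier work is that of G\"o\"os, Jain and Watson \cite{gjw}, who obtained the bound $2^{\Omega(n/\log n)}$ for the stable set polytopes of explicit graphs on $n$ nodes. To our knowledge, this is the strongest bound previously proved for any explicit $0/1$-polytope. Bounds of the form $2^{\Omega(n)}$ are known for related monotone models of computation \cite{pitassi}, but they are not known to imply bounds on extension complexity.

We adopt the overall strategy of \cite{gjw}, which in turn draws on \cite{raz,goos_pitassi,rothvoss_matching}. There, the slack is the number of violated constraints of an unsatisfiable parity system, minus one. An instance of disjointness is planted so that each common element creates two violations, the planting is hidden by a random self-reduction, and a count of triples of violations gives a contradiction. The two violations of each pair are joined by a path in a sparse graph. The paths have to be edge-disjoint and their typical length is logarithmic, which is the origin of the factor $\log n$.

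Two ingredients are new here. First, the paths are replaced by a Fourier transform over a field of constant size. Since it diagonalizes all translations at once, $k$ pairs can be joined using only $O(k)$ coordinates. Second, five mutually orthogonal copies of this link are arranged in a cycle, which reduces the final count to the fact that a pentagon has no three independent vertices. The results are as follows.
\begin{itemize}
\item Theorem~\ref{thm:main} gives, for every $m\ge1$, an explicit binary linear code of length $n=100\cdot3^m$ whose convex hull has extension complexity at least $2^{n/3800}$. This solves the problem stated above.
\item Corollary~\ref{cor:good} extends the exponential bound to all large lengths and to asymptotically good codes.
\item Corollary~\ref{cor:sparse} trades the weight of the parity checks against the exponent. Checks of weight $O(n^\varepsilon)$ still allow the bound $2^{\Omega(n)}$.
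\end{itemize}

Section~\ref{sec:polytopes} collects the background on polytopes, a lemma on disjoint sets, and the Fourier transform. The codes are constructed and the lower bound is proved in Section~\ref{sec:main}. Section~\ref{sec:variants} treats codes with additional properties, and Section~\ref{sec:conclusions} lists the questions that remain.

\section{Codeword Polytopes}
\label{sec:polytopes}

Logarithms are to base $2$, and $\wt(\cdot)$ denotes the Hamming weight. Binary vectors are regarded as real vectors with entries $0$ and $1$ whenever convex hulls or real affine functions are involved. A family of linear codes is called \emph{explicit} if a generator matrix can be computed deterministically in time polynomial in the length.

\begin{definition}
The \emph{codeword polytope} of a code $\mathcal{C}\subset\F_2^n$ is $P(\mathcal{C})=\conv(\mathcal{C})\subset\R^n$.
\end{definition}

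\begin{definition}
An \emph{extended formulation} of a polytope $P$ is a system of real linear equations and inequalities, in any number of variables, whose solution set is mapped onto $P$ by an affine map. The \emph{extension complexity} $\xc(P)$ is the least number of inequalities in such a system.
\end{definition}

\begin{remark}\label{rmk:projection}
If $P$ is an affine image of $P'$, then $\xc(P')\ge\xc(P)$. In particular, appending coordinates to the codewords of a code cannot decrease the extension complexity.
\end{remark}

\begin{remark}\label{rmk:ml}
Consider a linear program with a fixed feasible region, in which the channel output enters only through the cost $\sum_i\gamma_ic_i$. Here $c_1,\ldots,c_n$ are among the variables and the $\gamma_i$ are the log-likelihood ratios. If its value equals the ML value $\min_{c\in\mathcal{C}}\sum_i\gamma_ic_i$ for all $\gamma\in\R^n$, then the feasible region projects onto $P(\mathcal{C})$. Such an exact decoder thus has at least $\xc(P(\mathcal{C}))$ inequalities.
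\end{remark}

\subsection{Nonnegative Factorizations}

\begin{definition}
The \emph{nonnegative rank} $\rk_+(M)$ of a matrix $M:\mathcal{X}\times\mathcal{Y}\to\R_{\ge0}$ is the least $r$ such that
\[
M(X,Y)=\sum_{j=1}^rA_j(X)B_j(Y)
\]
for some functions $A_j:\mathcal{X}\to\R_{\ge0}$ and $B_j:\mathcal{Y}\to\R_{\ge0}$.
\end{definition}

We need one direction of Yannakakis' theorem, and recall its short proof.

\begin{proposition}[\cite{yannakakis}]\label{prop:yannakakis}
Let $\mathcal{C}\subset\F_2^n$ have at least two elements, and let $(L_Y)_{Y\in\mathcal{Y}}$ be finitely many real affine functions that are nonnegative on $\mathcal{C}$. Then the matrix $(L_Y(c))_{c\in\mathcal{C},Y\in\mathcal{Y}}$ has nonnegative rank at most $\xc(P(\mathcal{C}))$.
\end{proposition}

\begin{proof}
Let $Q$ be the solution set of an extended formulation with $r$ inequalities, and pull all affine functions back to $Q$. By linear programming duality, an affine function with minimum $0$ on $Q$ agrees on $Q$ with a nonnegative combination of the $r$ slacks. Some coordinate $c_i$ takes both values on $\mathcal{C}$. The statement then applies to $c_i$ and $1-c_i$, and hence the constant $1$ is such a combination as well. Therefore so is every $L_Y$. Evaluating at one preimage of each codeword gives the factorization.
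\end{proof}

\subsection{A Lemma on Disjoint Sets}

For probability vectors $p,q$ of the same length, the squared \emph{Hellinger distance} is
\[
h^2(p,q)=\frac12\sum_j\bigl(\sqrt{p_j}-\sqrt{q_j}\bigr)^2=1-\sum_j\sqrt{p_jq_j}.
\]

\begin{proposition}[\cite{lin,baryossef}]\label{prop:lin}
Let $b$ be a uniform bit, and let the random variable $J$ have law $p$ given $b=0$ and law $q$ given $b=1$. Then the mutual information satisfies $I(b;J)\ge h^2(p,q)$.
\end{proposition}

The next lemma is a form of the information-theoretic bound for disjointness \cite{baryossef,braverman,braun}. We prove it because we need to keep track of which terms of the factorization contribute.

Let $G$ be a set of size $k\ge1$, and consider the following experiment.
\begin{enumerate}
\item Choose $i\in G$ uniformly.
\item Choose a uniform subset $D\subset G\setminus\{i\}$, and let $D'=G\setminus(D\cup\{i\})$.
\item Choose independent uniform subsets $a\subset D$ and $b\subset D'$.
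\end{enumerate}
Write $a^+=a\cup\{i\}$ and $b^+=b\cup\{i\}$, so that $a^+\cap b^+=\{i\}$.

\begin{lemma}\label{lem:disjoint}
Let $A_j,B_j$, $1\le j\le r$, be nonnegative functions on the subsets of $G$ such that $\sum_jA_j(a)B_j(b)=1$ whenever $a\cap b=\emptyset$. Suppose that $\delta=4(\log r)/k\le1$. Define
\[
\mathcal{J}(i,D)=\bigl\{j \bigm| A_j(a')>0\text{ for some }a'\subset D,\text{ and }B_j(b')>0\text{ for some }b'\subset D'\bigr\}.
\]
Then, in the above experiment,
\[
\E\sum_{j\in\mathcal{J}(i,D)}A_j(a^+)B_j(b^+)\ge(1-\delta)^2.
\]
\end{lemma}

\begin{proof}
For fixed $i$ and $D$, let $A_j^0,A_j^1,B_j^0,B_j^1$ be the averages of $A_j(a),A_j(a^+),B_j(b),B_j(b^+)$, respectively. The pairs $(a,b)$, $(a^+,b)$ and $(a,b^+)$ are disjoint, so
\[
p_j=A_j^0B_j^0,\qquad q_j=A_j^1B_j^0,\qquad q_j'=A_j^0B_j^1
\]
define three probability vectors. Moreover, $\mathcal{J}(i,D)=\{j\mid p_j>0\}$.

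Let $S$ and $U$ be independent uniform subsets of $G$. Given $S$ and $U$, let $J$ take the value $j$ with probability $A_j(U\cap S)B_j(U\setminus S)$. The indicators $U_i$ of the events $i\in U$ are independent given $S$, whence
\[
\sum_{i\in G}I(U_i;J\mid S)\le I(U;J\mid S)\le\log r.
\]
Fix $i$ and $S$, and put $D=S\setminus\{i\}$. Given $U_i=0$, the law of $J$ is $p$. Given $U_i=1$, it is $q$ if $i\in S$ and $q'$ otherwise. The event $i\in S$ has probability $1/2$ and is independent of $D$. Proposition~\ref{prop:lin} therefore gives
\[
\tfrac12\,\E\bigl[h^2(p,q)+h^2(p,q')\bigr]\le\frac{\log r}{k}.
\]
As $h^2(q,q')\le2h^2(p,q)+2h^2(p,q')$, it follows that $\E\,h^2(q,q')\le\delta$.

Finally, $q_jq_j'=p_jA_j^1B_j^1$. By the Cauchy--Schwarz inequality,
\[
\bigl(1-h^2(q,q')\bigr)^2=\Biggl(\sum_{j\in\mathcal{J}(i,D)}\sqrt{p_j}\sqrt{A_j^1B_j^1}\Biggr)^2\le\sum_{j\in\mathcal{J}(i,D)}A_j^1B_j^1.
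\]
The expectation of the right-hand side is the quantity in the statement. By convexity, that of the left-hand side is at least $(1-\delta)^2$.
\end{proof}

\subsection{The Fourier Transform over $\F_4$}

Let $\F_4=\F_2(\zeta)$, where $\zeta^2+\zeta+1=0$. The Galois group of $\F_4/\F_2$ is generated by $\sigma:\mu\mapsto\mu^2$, and the trace and norm are $\Tr(\mu)=\mu+\sigma(\mu)$ and $\Nm(\mu)=\mu\sigma(\mu)$. Note that $\zeta^3=1$, $\sigma(\zeta)=\zeta^{-1}$ and $\Tr(\zeta)=\Nm(\zeta)=1$.

From now on, $m\ge1$, $G=\F_3^m$ and $k=|G|=3^m$.

\begin{definition}
The \emph{Fourier transform} of $f:G\to\F_2$ is the function
\[
\hat f:G\to\F_4;\qquad\xi\mapsto\sum_{i\in G}f(i)\zeta^{\xi\cdot i},
\]
where $\xi\cdot i\in\F_3$ is the standard inner product.
\end{definition}

\begin{lemma}\label{lem:fourier}
Let $f,g:G\to\F_2$.
\begin{itemize}
\item[(i)] We have $\sum_{\xi\in G}\hat f(\xi)\,\sigma(\hat g(\xi))=\sum_{i\in G}f(i)g(i)$.
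\item[(ii)] If $s\in G$ and $f'(i)=f(i-s)$ for all $i$, then $\hat f'(\xi)=\zeta^{\xi\cdot s}\hat f(\xi)$.
\end{itemize}
\end{lemma}

\begin{proof}
The left-hand side of (i) equals $\sum_{i,i'}f(i)g(i')\sum_\xi\zeta^{\xi\cdot(i-i')}$. For $i\ne i'$ the inner sum vanishes, since $1+\zeta+\zeta^2=0$. For $i=i'$ it equals $3^m$, which is $1$ in $\F_4$. Part (ii) is a change of variable.
\end{proof}

\section{Codes with Exponential Extension Complexity}
\label{sec:main}

We first describe a network with $10k$ nodes and a bilinear map on it. The code will have a bounded number of coordinates at each node.

\subsection{A Network with Five Links}

The set of nodes is
\[
N=\{t_{l,i}\mid l\in\Z_5,\ i\in G\}\cup\{u_{l,\xi}\mid l\in\Z_5,\ \xi\in G\}.
\]
We call the $t_{l,i}$ \emph{terminals} and the $u_{l,\xi}$ \emph{frequency nodes}. The terminals form five groups, indexed by $l$. The $l^{\text{th}}$ link joins group $l$ to group $l+1$ through the nodes $u_{l,\xi}$. A node is identified with the corresponding unit vector of $\F_2^N$.

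Let $V$ be the $\F_2$-vector space of all tuples $v=(f_l,f_l')_{l\in\Z_5}$ of ten functions $G\to\F_2$. Let $V_l\subset V$ be the subspace in which only $f_l$ and $f_l'$ may be nonzero.

\begin{definition}\label{def:phi}
For $v=(f_l,f_l')_l$ and $w=(g_l,g_l')_l$ in $V$, define $\Phi(v,w)\in\F_2^N$ by
\begin{align*}
\Phi(v,w)(t_{l,i})&=f_l(i)g_l(i)+f_{l-1}'(i)g_{l-1}'(i),\\
\Phi(v,w)(u_{l,\xi})&=\Tr\Bigl(\zeta\hat f_l(\xi)\,\sigma(\hat g_l(\xi))+\zeta\hat f_l'(\xi)\,\sigma(\hat g_l'(\xi))\Bigr).
\end{align*}
For $l\in\Z_5$, $s\in G$ and $a\subset G$, let $\iota_{l,s}(a)$ be the element of $V_l$ in which $f_l$ is the indicator function of $a$, and $f_l'$ is that of the translate $a+s$.
\end{definition}

\begin{proposition}\label{prop:network}
The map $\Phi$ is $\F_2$-bilinear and has the following properties.
\begin{itemize}
\item[(i)] The weight of $\Phi(v,w)$ is even for all $v,w\in V$.
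\item[(ii)] If $v\in V_l$ and $w\in V_{l'}$ with $l\ne l'$, then $\Phi(v,w)=0$.
\item[(iii)] For all $l\in\Z_5$, $s\in G$ and $a,b\subset G$,
\[
\Phi\bigl(\iota_{l,s}(a),\iota_{l,s}(b)\bigr)=\sum_{i\in a\cap b}\bigl(t_{l,i}+t_{l+1,i+s}\bigr).
\]
\end{itemize}
\end{proposition}

\begin{proof}
Bilinearity and (ii) hold because every term in Definition~\ref{def:phi} is bilinear and pairs two functions with the same index.

For (i), let $\eta\in\F_2$ be the sum of the entries of $\Phi(v,w)$ at the terminals. By Lemma~\ref{lem:fourier}(i), the sum of the entries at the frequency nodes is $\Tr(\zeta\eta)=\eta$. The total is thus $0$.

For (iii), the entries at the terminals are as claimed, and only the frequency nodes of link $l$ need to be examined. By Lemma~\ref{lem:fourier}(ii),
\[
\hat f_l'(\xi)\,\sigma(\hat g_l'(\xi))=\Nm(\zeta^{\xi\cdot s})\,\hat f_l(\xi)\,\sigma(\hat g_l(\xi))=\hat f_l(\xi)\,\sigma(\hat g_l(\xi)).
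\]
The two terms at $u_{l,\xi}$ therefore cancel.
\end{proof}

\begin{example}
Let $m=1$, $s=1$, $a=\{0,1\}$ and $b=\{1,2\}$. Listing the values at $\xi=0,1,2$, we find
\[
\hat f_l=(0,\zeta^2,\zeta),\qquad\hat g_l=\hat f_l'=(0,1,1),\qquad\hat g_l'=(0,\zeta,\zeta^2).
\]
Both $\hat f_l\,\sigma(\hat g_l)$ and $\hat f_l'\,\sigma(\hat g_l')$ equal $(0,\zeta^2,\zeta)$. Nothing remains at the frequency nodes, and the value of $\Phi$ is $t_{l,1}+t_{l+1,2}$.
\end{example}

\subsection{The Codes and Their Slack Matrix}

Define the sets
\[
\mathcal{X}=\{(x,v)\in\F_2^N\times V\mid\wt(x)\text{ is even}\},\qquad
\mathcal{Y}=\{(y,w)\in\F_2^N\times V\mid\wt(y)\text{ is odd}\}.
\]
The first is the message space of the code, and the second will index inequalities.

\begin{definition}\label{def:code}
For $X=(x,v)\in\mathcal{X}$ with $v=(f_l,f_l')_l$, let $c(X)$ be the binary word with coordinates
\begin{align*}
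c(t_{l,i};\mu,\mu')&=x(t_{l,i})+\mu f_l(i)+\mu'f_{l-1}'(i),&&\mu,\mu'\in\F_2,\\
c(u_{l,\xi};\mu,\mu')&=x(u_{l,\xi})+\Tr\bigl(\mu\hat f_l(\xi)+\mu'\hat f_l'(\xi)\bigr),&&\mu,\mu'\in\F_4,
\end{align*}
where $l\in\Z_5$ and $i,\xi\in G$. We set $\mathcal{C}_m=\{c(X)\mid X\in\mathcal{X}\}$.
\end{definition}

There are $4$ coordinates at each terminal and $16$ at each frequency node, so the length is $n=100k$. The encoding is $\F_2$-linear. It is injective, since the coordinates with $\mu=\mu'=0$ give $x$, and the terminals then give $v$. Thus $\mathcal{C}_m$ is a linear code of dimension $20k-1$, and the formulas above show that it is explicit.

For $X=(x,v)\in\mathcal{X}$ and $Y=(y,w)\in\mathcal{Y}$, put
\begin{equation}\label{eqn:slack}
z(X,Y)=x+y+\Phi(v,w),\qquad M(X,Y)=\wt\bigl(z(X,Y)\bigr)-1.
\end{equation}
By Proposition~\ref{prop:network}(i), the weight of $z(X,Y)$ is odd. Hence $M$ is nonnegative.

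\begin{lemma}\label{lem:slack}
We have $\xc(P(\mathcal{C}_m))\ge\rk_+(M)$.
\end{lemma}

\begin{proof}
Fix $Y=(y,w)$ with $w=(g_l,g_l')_l$. At each node $e\in N$ select one coordinate $c_e$, by taking
\[
(\mu,\mu')=\begin{cases}
\bigl(g_l(i),\,g_{l-1}'(i)\bigr)&\text{if }e=t_{l,i},\\
\bigl(\zeta\sigma(\hat g_l(\xi)),\,\zeta\sigma(\hat g_l'(\xi))\bigr)&\text{if }e=u_{l,\xi}.
\end{cases}
\]
In the codeword $c(X)$, this coordinate equals $x(e)+\Phi(v,w)(e)$. Therefore the real affine function
\[
L_Y(c)=\sum_{e:\,y(e)=0}c_e+\sum_{e:\,y(e)=1}(1-c_e)-1
\]
satisfies $L_Y(c(X))=M(X,Y)\ge0$ for all $X$, and Proposition~\ref{prop:yannakakis} applies.
\end{proof}

\begin{remark}
The selected coordinates form the support of a dual codeword, and $L_Y\ge0$ is one of the familiar odd-set inequalities attached to it \cite{barahona,feldman}.
\end{remark}

We next record the random self-reduction of $M$, the counterpart of the one used in \cite{goos_pitassi,gjw}. For a vector $Z\in\F_2^N$ of odd weight, let
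\[
\Omega_Z=\{(X,Y)\in\mathcal{X}\times\mathcal{Y}\mid z(X,Y)=Z\}.
\]
This set is nonempty, as it contains $((0,0),(Z,0))$. For $\theta=((x_0,v_0),(y_0,w_0))\in\mathcal{X}\times\mathcal{Y}$ and $\alpha,\beta\in V$, define
\begin{equation}\label{eqn:moves}
X_\theta(\alpha)=\bigl(x_0+\Phi(\alpha,w_0),\,v_0+\alpha\bigr),\qquad
Y_\theta(\beta)=\bigl(y_0+\Phi(v_0,\beta),\,w_0+\beta\bigr).
\end{equation}
These lie in $\mathcal{X}$ and $\mathcal{Y}$, respectively, by Proposition~\ref{prop:network}(i).

\begin{lemma}\label{lem:selfreduction}
For fixed $\alpha,\beta\in V$, the map $\theta\mapsto(X_\theta(\alpha),Y_\theta(\beta))$ is a bijection from $\Omega_Z$ onto $\Omega_{Z+\Phi(\alpha,\beta)}$.
\end{lemma}

\begin{proof}
The map is a permutation of $\mathcal{X}\times\mathcal{Y}$, since from the image one recovers first $v_0,w_0$ and then $x_0,y_0$. Expanding $\Phi(v_0+\alpha,w_0+\beta)$ by bilinearity gives
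\[
z\bigl(X_\theta(\alpha),Y_\theta(\beta)\bigr)=x_0+y_0+\Phi(v_0,w_0)+\Phi(\alpha,\beta).\qedhere
\]
\end{proof}

\subsection{The Lower Bound}

\begin{theorem}\label{thm:main}
For every $m\ge1$, the explicit binary linear code $\mathcal{C}_m$ of length $n=100k=100\cdot3^m$ satisfies
\[
\xc\bigl(P(\mathcal{C}_m)\bigr)\ge2^{k/38}=2^{n/3800}.
\]
\end{theorem}

\begin{proof}
Consider a factorization
\begin{equation}\label{eqn:factorization}
M(X,Y)=\sum_{j=1}^rA_j(X)B_j(Y)
\end{equation}
with nonnegative $A_j,B_j$. By Lemma~\ref{lem:slack}, it suffices to prove that $\log r\ge k/38$. Put $\delta=4(\log r)/k$. We may assume that $\delta\le1$.

Choose $i_l\in G$, $l\in\Z_5$, independently and uniformly, and let
\[
Z=\sum_{l\in\Z_5}t_{l,i_l},\qquad\pi_l=t_{l,i_l}+t_{l+1,i_{l+1}}.
\]
Thus $Z$ consists of one terminal from each group, and the $\pi_l$ are the sides of a pentagon on these terminals. Then choose $\omega=(X,Y)=((x,v),(y,w))$ uniformly from $\Omega_Z$. Note that $\omega$ determines $Z$ and the $\pi_l$, and that $M(X,Y)=4$.

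Call $l$ \emph{removable} for $(\omega,j)$ if there exist $\alpha,\beta\in V_l$ such that
\begin{equation}\label{eqn:removable}
A_j\bigl(x+\Phi(\alpha,w)+\pi_l,\,v+\alpha\bigr)>0\quad\text{and}\quad
B_j\bigl(y+\Phi(v,\beta)+\pi_l,\,w+\beta\bigr)>0.
\end{equation}
The arguments lie in $\mathcal{X}$ and $\mathcal{Y}$, because $\pi_l$ and all values of $\Phi$ have even weight. Define
\[
\rho_l=\E\sum_{j:\ l\text{ is removable for }(\omega,j)}A_j(X)B_j(Y).
\]
We bound $\sum_l\rho_l$ from above and from below.

\emph{Upper bound.} Suppose that $l$ and $l+2$ are both removable for $(\omega,j)$. Use the first condition in \eqref{eqn:removable} for $l$ and the second for $l+2$. This yields $\alpha\in V_l$ and $\beta\in V_{l+2}$ such that
\[
X'=\bigl(x+\Phi(\alpha,w)+\pi_l,\,v+\alpha\bigr),\qquad Y'=\bigl(y+\Phi(v,\beta)+\pi_{l+2},\,w+\beta\bigr)
\]
satisfy $A_j(X')B_j(Y')>0$. On the other hand, bilinearity and Proposition~\ref{prop:network}(ii) give
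\[
z(X',Y')=Z+\pi_l+\pi_{l+2}+\Phi(\alpha,\beta)=t_{l+4,i_{l+4}}.
\]
Hence $M(X',Y')=0$, which contradicts \eqref{eqn:factorization}.

The pairs $\{l,l+2\}$ form a $5$-cycle on $\Z_5$, so any three elements of $\Z_5$ contain such a pair. Consequently, at most two indices are removable for each $(\omega,j)$, and
\begin{equation}\label{eqn:upper}
\sum_{l\in\Z_5}\rho_l\le2\,\E\,M(X,Y)=8.
\end{equation}

\emph{Lower bound.} Fix $l$, and write
\[
i=i_l,\qquad s=i_{l+1}-i_l,\qquad T=Z+\pi_l,\qquad\iota=\iota_{l,s}.
\]
Here $T$ consists of the three chosen terminals outside the groups $l$ and $l+1$. The variables $i$, $s$ and $T$ are independent, and $i$ is uniform in $G$.

We generate $\omega$ in a second way. First choose $s$ and $T$, and then choose $\theta=((x_0,v_0),(y_0,w_0))$ uniformly from $\Omega_T$. Independently, choose $i,D,a,b$ as in the experiment of Lemma~\ref{lem:disjoint}. Set
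\[
\omega=(X,Y)=\bigl(X_\theta(\iota(a^+)),\,Y_\theta(\iota(b^+))\bigr).
\]
Since $a^+\cap b^+=\{i\}$, Proposition~\ref{prop:network}(iii) gives $\Phi(\iota(a^+),\iota(b^+))=\pi_l$. By Lemma~\ref{lem:selfreduction}, conditionally on $s,T,i,D,a,b$, the pair $\omega$ is uniform in $\Omega_{T+\pi_l}=\Omega_Z$. It thus has the same distribution as before.

Now fix $s$, $T$ and $\theta$. For arbitrary subsets $a',b'\subset G$, define
\[
\tilde A_j(a')=\tfrac12A_j\bigl(X_\theta(\iota(a'))\bigr),\qquad\tilde B_j(b')=B_j\bigl(Y_\theta(\iota(b'))\bigr).
\]
If $a'\cap b'=\emptyset$, then $\Phi(\iota(a'),\iota(b'))=0$. By Lemma~\ref{lem:selfreduction}, the two arguments then form an element of $\Omega_T$, where $M$ takes the value $2$. Hence $\sum_j\tilde A_j(a')\tilde B_j(b')=1$, and Lemma~\ref{lem:disjoint} applies to the functions $\tilde A_j,\tilde B_j$. Let $\mathcal{J}(i,D)$ be the set defined there.

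We claim that $l$ is removable for $(\omega,j)$ whenever $j\in\mathcal{J}(i,D)$. Take $a'\subset D$ and $b'\subset D'$ with $\tilde A_j(a')>0$ and $\tilde B_j(b')>0$, and let
\[
\alpha=\iota(a^+)+\iota(a')\in V_l,\qquad\beta=\iota(b^+)+\iota(b')\in V_l.
\]
As $a'\cap b^+=a^+\cap b'=\emptyset$, Proposition~\ref{prop:network}(iii) shows that
\[
\Phi(\alpha,\iota(b^+))=\Phi(\iota(a^+),\beta)=\pi_l.
\]
Write $\omega=((x,v),(y,w))$, so that $v=v_0+\iota(a^+)$ and $w=w_0+\iota(b^+)$. By \eqref{eqn:moves},
\begin{align*}
X_\theta(\iota(a'))&=\bigl(x+\Phi(\alpha,w_0),\,v+\alpha\bigr)=\bigl(x+\Phi(\alpha,w)+\pi_l,\,v+\alpha\bigr),\\
Y_\theta(\iota(b'))&=\bigl(y+\Phi(v_0,\beta),\,w+\beta\bigr)=\bigl(y+\Phi(v,\beta)+\pi_l,\,w+\beta\bigr).
\end{align*}
The function $A_j$ is positive at the first of these points and $B_j$ at the second. This is \eqref{eqn:removable}, and the claim follows.

Applying Lemma~\ref{lem:disjoint} and averaging over $s$, $T$ and $\theta$, we obtain
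\begin{equation}\label{eqn:lower}
\rho_l\ge2\,\E\sum_{j\in\mathcal{J}(i,D)}\tilde A_j(a^+)\tilde B_j(b^+)\ge2(1-\delta)^2.
\end{equation}

\emph{Conclusion.} Summing \eqref{eqn:lower} over the five values of $l$ and comparing with \eqref{eqn:upper} gives $10(1-\delta)^2\le8$. Therefore
\[
\log r=\frac{\delta k}{4}\ge\frac k4\Bigl(1-\frac{2}{\sqrt5}\Bigr)>\frac{k}{38}.\qedhere
\]
\end{proof}

\begin{remark}
The lower bound \eqref{eqn:lower} requires $i_l$ to be uniform given the shift $s$ and the three other terminals, and this for all five values of $l$. We ensured it by choosing the five terminals independently, so each link has to realize every shift. Proposition~\ref{prop:network}(iii) provides all $k$ shifts with the same $k$ frequency nodes, and this is why no logarithmic factor is lost.
\end{remark}

\section{Good Codes and Codes with Sparse Checks}
\label{sec:variants}

The codes $\mathcal{C}_m$ are defined only for special lengths, have small minimum distance, and are described by dense linear relations. We now address these points by appending coordinates.

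\subsection{Arbitrary Length and Linear Distance}

\begin{corollary}\label{cor:good}
For every $n\ge300$, there is an explicit binary linear code of length $n$ whose codeword polytope has extension complexity at least $2^{n/11400}$. Moreover, there is an explicit family of binary linear codes of lengths $n\to\infty$, with rate and relative distance bounded away from zero, whose codeword polytopes have extension complexity $2^{\Omega(n)}$.
\end{corollary}

\begin{proof}
For the first statement, take the largest $m$ with $100\cdot3^m\le n$, and pad $\mathcal{C}_m$ with zeros. Then $k>n/300$, and Theorem~\ref{thm:main} gives the bound.

For the second, Justesen's codes \cite{justesen} provide an explicit injective linear map $\psi:\F_2^{100k}\to\F_2^{O(k)}$ whose image has minimum distance $\Omega(k)$. The code $\{(c,\psi(c))\mid c\in\mathcal{C}_m\}$ has length $O(k)$, dimension $20k-1$ and minimum distance $\Omega(k)$. By Remark~\ref{rmk:projection}, its polytope has extension complexity at least $2^{k/38}$.
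\end{proof}

\subsection{Parity Checks of Small Weight}

\begin{corollary}\label{cor:sparse}
For $1\le d\le m$, there is an explicit binary linear code of length $(120+20d)k$, defined by parity checks of weight at most $2\cdot3^{\lceil m/d\rceil}+1$, whose codeword polytope has extension complexity at least $2^{k/38}$.
\end{corollary}

\begin{proof}
Split the $m$ coordinates of $G$ into $d$ blocks of size at most $\lceil m/d\rceil$, and compute the Fourier transform one block at a time. Each of the $d$ stages produces $k$ elements of $\F_4$, each of which is a linear combination of at most $3^{\lceil m/d\rceil}$ elements of the preceding stage. In the basis $\{1,\zeta\}$, every bit of a stage is thus a sum of at most $2\cdot3^{\lceil m/d\rceil}$ bits of the preceding one.

Append to each codeword $c(x,v)$ the $10k$ bits of $v$, the $20dk$ bits of all stages of the ten transforms, and the $10k$ partial sums of the entries $x(e)=c(e;0,0)$, taken in a fixed order. The resulting linear code is defined by the following checks:
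\begin{itemize}
\item the equations for the stages, of weight at most $2\cdot3^{\lceil m/d\rceil}+1$;
\item the equations for the partial sums, including the vanishing of the last one, of weight at most $3$;
\item the equations of Definition~\ref{def:code} with $(\mu,\mu')\ne(0,0)$, of weight at most $6$.
\end{itemize}
The bound follows from Remark~\ref{rmk:projection} and Theorem~\ref{thm:main}.
\end{proof}

\begin{example}
For fixed $d$, the codes of Corollary~\ref{cor:sparse} have length $n=\Theta(k)$, checks of weight $O(n^{1/d})$, and extension complexity $2^{\Omega(n)}$. At the other end, $d=m$ gives checks of weight at most $7$ and length $n=\Theta(k\log k)$. The bound then reads $2^{\Omega(n/\log n)}$, the same order as in \cite{gjw}.
\end{example}

\section{Conclusions}
\label{sec:conclusions}

We have constructed explicit $0/1$-polytopes in $\R^n$ with extension complexity $2^{\Omega(n)}$, matching the counting bound up to the constant in the exponent. They are codeword polytopes of binary linear codes, which can be chosen to be asymptotically good. For these codes, exact ML decoding by a linear program in the sense of Remark~\ref{rmk:ml} requires exponentially many inequalities, whatever auxiliary variables are used.

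The constant $1/3800$ has not been optimized, and it is far from the constant $1/2$ given by counting. Our argument also does not give the bound $2^{\Omega(n)}$ for codes with checks of bounded weight, or for stable set polytopes of graphs on $n$ nodes. For the former, it would suffice to find a map with the properties of Proposition~\ref{prop:network} whose associated code can be described by $O(k)$ checks of bounded weight.

\end{document}
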